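# Sorting networks of optimal depth under random comparator faults

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct comparator networks of depth $O(\log n)$ that, with high probability, still sort all inputs after each comparator has been deleted independently with any fixed probability $\rho<1$. The best previous depth known to us is $O(\log n\log\log n)$. More generally, we determine the optimal depth and size, up to absolute constants, for every fault rate, error probability and number of additional adversarial faults.

## 1. Introduction

A *comparator* $[i:j]$, with $i<j$, puts the smaller of the values on wires $i,j$ on wire $i$ and the larger on wire $j$. A *network* is a sequence of layers of disjoint comparators. Its *depth* is the number of layers, and its *size* is the number of comparators. In the *passive fault* model of Yao and Yao [13], a faulty comparator does nothing. Logarithms are to base 2.

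Delete each comparator of a network independently with probability $\rho$. Call the network **$(\rho,\delta,k)$-tolerant** if, with probability at least $1-\delta$, what remains sorts all inputs, and still does so after any set of at most $k$ further comparators is deleted.

### Previous results

For random faults, take $\rho$ fixed, $\delta=1/n$ and $k=0$.

- Repeating each comparator of the Ajtai–Komlós–Szemerédi (AKS) network [1] gives depth $O(\log^2 n)$.
- Leighton, Ma and Plaxton [6], answering a question of Yao and Yao, obtained depth $O(\log n\log\log n)$ and size $O(n\log n\log\log n)$.
- Ma [7] obtained the optimal *size* $O(n\log n)$.

For $k$ worst-case faults and no random faults, Yao and Yao showed that $k(2n-3)$ additional comparators suffice. Piotrów [9] obtained the optimal depth $\Theta(\log n+k)$; see also Stachowiak [10]. These results do not cover random faults, which hit a constant fraction of the comparators.

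To my knowledge, it has remained open whether depth $O(\log n)$ is possible under random faults. I did not have the full texts of [6] and [7]; the depth bound of [6] and the result of [7] are quoted from memory.

### The result

**Theorem 1.** Let $n\ge2$ and $k\ge0$ be integers, and let $0<\rho<1$ and $0<\delta\le1/2$. Put
$$\Lambda=\log n+\frac{k}{1-\rho}+\frac{\log(n/\delta)}{\log(1/\rho)}.$$
The minimum depth of a $(\rho,\delta,k)$-tolerant network on $n$ wires is $\Theta(\Lambda)$. The minimum size is $\Theta(n\Lambda)$. The implied constants are absolute.

In particular, **for every fixed $\rho<1$, depth $O(\log n)$ suffices for error probability $1/\mathrm{poly}(n)$.** This holds even if an adversary sees the random faults and then adds $O(\log n)$ more.

The new parts are the depth upper bound and its tight joint dependence on all four parameters. The lower bound is elementary, and I do not claim size $O(n\log n)$ for fixed $\rho$ as new. As with AKS, the constants are impractically large.

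### Method

In their work on noisy group testing, Teo and Scarlett [12] run noisy binary search at low confidence, let a few mistakes through, and pay for high confidence only when certifying and correcting. The costs of search and of confidence then add instead of multiplying. We carry this idea over to networks, where nothing can be adaptive.

1. We build a constant-depth round in which every misplaced item takes a step of a self-correcting binary search for its destination (Sections 3 and 4).
2. From it we obtain a network of depth $O(\log n)$ that almost sorts, but only with probability $n^{-O(1)}$ (Section 5).
3. A dimension-free inequality shows that, at half the fault rate, the same network misplaces only $O(L)$ items with probability $1-2^{-L}$, for any $L\geq \log n$. We correct these in depth $O(L)$ (Section 6).

Search with backtracking goes back to Feige, Raghavan, Peleg and Upfal [3]. Halvers and the shrinking of scales come from AKS, and recursion on polynomially shrinking blocks is used in [6]. Correction networks appear in [9, 10]. The proof of Lemma 4 uses Talagrand's induction method [11].

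## 2. Preliminaries

The *fault set* $F$ at *rate* $\rho$ contains each comparator independently with probability $\rho$. A family of fault sets is *down-closed* if it is closed under taking subsets. Lowering the rate cannot lower the probability of such a family. By Harris's inequality [4], an intersection of down-closed events has probability at least the product of their probabilities.

### 2.1 Zero-one inputs

By the zero-one principle [5], it suffices to sort vectors $x\in\{0,1\}^n$. Say that $x$ has *type* $t$ if it has $t$ zeros; we may assume $0<t<n$. A position is *misplaced* if $x$ differs there from the sorted vector of type $t$. Let $e(x)$ be the number of misplaced positions. Exactly half of them hold ones. Let $\operatorname{rad}(x)$ be the least $D\ge0$ such that all misplaced positions lie in $(t-D,t+D]$.

We use two elementary facts.

- **(F1)** A comparator, faulty or not, increases neither $e$ nor $\operatorname{rad}$.
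- **(F2)** Changing the status of $f$ comparators changes the output in at most $2f$ positions.

Fact (F2) holds because no gate increases the Hamming distance between two zero-one vectors. It remains true if some faulty comparators exchange their inputs.

Say that a network *takes $P$ to $P'$ with probability $\pi$* if the following holds. For each $t$ there is a down-closed family of fault sets, of probability at least $\pi$, under each of which **every** type-$t$ input with property $P$ yields an output with property $P'$.

**Padding.** We may add virtual wires holding zeros on the left and ones on the right. Comparators touching them do nothing and can be omitted. In the analysis we give these comparators independent faults too, which has no effect on the output.

**Windows.** Let $\mathcal A$ be a network on $4D$ wires. To apply $\mathcal A$ *in windows* means to apply it to all intervals $(4Di,4Di+4D]$, and then to all intervals $(4Di+2D,4Di+6D]$. One of these intervals, determined by $t$, contains $(t-D,t+D]$. By (F1), on inputs with $\operatorname{rad}\le D$, the resulting network inherits the guarantees of $\mathcal A$ concerning upper bounds on $e$ and $\operatorname{rad}$.

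### 2.2 Fault-free components

We use the following standard consequence of the existence of expanders.

**Halvers** [1, 8]. For every $\varepsilon>0$ and disjoint wire sets $U,V$ of equal size $\mu$, there is an *$\varepsilon$-halver* $U\to V$, whose depth is bounded in terms of $\varepsilon$ alone. Each of its comparators joins $U$ to $V$ and puts the larger value in $V$. For every $\kappa\le\mu$, an input with $\kappa$ ones leaves at most $\varepsilon\kappa$ ones in $U$, and an input with $\kappa$ zeros leaves at most $\varepsilon\kappa$ zeros in $V$.

**Lemma 2 (separator).** Let $V^-,S,V^+$ be disjoint, with $|V^\pm|=\mu$ and $|S|=b\mu$ for an integer $b\ge1$. There is a network, of depth bounded in terms of $\varepsilon$ and $b$, with these properties.

- Each comparator sends its larger value from $V^-$ to $S$, or from $S$ to $V^+$.
- If there are $\kappa\le\mu$ ones, at most $\varepsilon\kappa$ of them end outside $V^+$.
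- If there are $\kappa\le\mu$ zeros, at most $\varepsilon\kappa$ of them end outside $V^-$.

*Proof.* Split $S$ into parts $S_1,\dots,S_b$ of size $\mu$, and let $\varepsilon_1=\varepsilon/(b+1)$. Make three passes of $\varepsilon_1$-halvers: all $S_i\to V^+$, then all $V^-\to S_i$, then all $S_i\to V^+$ again.

With $\kappa$ ones, $V^-$ holds at most $\varepsilon_1\kappa$ ones after the second pass, and so does each $S_i$ after the third. With $\kappa$ zeros, $V^+$ holds at most $\varepsilon_1\kappa$ zeros after the first pass, and so does each $S_i$ after the second. The third pass does not touch $V^-$. ∎

**Lemma 3 (near-sorter [1]).** For $\varepsilon>0$ and $M$ a power of two, there is a network on $M$ wires, of depth bounded in terms of $\varepsilon$, whose zero-one outputs are all within Hamming distance $\varepsilon M$ of a nondecreasing vector.

*Proof.* Apply an $(\varepsilon/2)$-halver from the left half to the right half. Recurse in both halves for $\lceil\log(2/\varepsilon)\rceil$ levels in all, or until single wires remain.

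After the first halver, up to $\varepsilon M/4$ exceptions, either the left half is all zeros or the right half is all ones. Repeat this argument in the other half. The exceptions total at most $\varepsilon M/2$, and the last interval contributes at most $\varepsilon M/2$. ∎

### 2.3 Low confidence implies few repairs

**Lemma 4.** Let $\mathcal G$ be a down-closed family of subsets of a finite set, with probability $\pi>0$ at rate $\rho$. Let $\operatorname{dist}(F,\mathcal G)$ be the least number of elements whose removal puts $F$ in $\mathcal G$. Then, for $F$ at rate $\rho/2$,
$$\mathbb E\,2^{\operatorname{dist}(F,\mathcal G)}\le1/\pi .$$

*Proof.* Induct on the size of the ground set; the empty case is trivial. Fix an element $c$. Among sets avoiding $c$, define
$$\mathcal G_0=\{G:G\in\mathcal G\},\qquad \mathcal G_1=\{G:G\cup\{c\}\in\mathcal G\}\subseteq\mathcal G_0 .$$
Let their probabilities at rate $\rho$ be $\pi_0$ and $y\pi_0$, where $0\le y\le1$. Then $\pi=\pi_0(1-\rho(1-y))$.

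If $c\notin F$, the distance is at most $\operatorname{dist}(F,\mathcal G_0)$. If $c\in F$, it is at most both $\operatorname{dist}(F\setminus\{c\},\mathcal G_1)$ and $1+\operatorname{dist}(F\setminus\{c\},\mathcal G_0)$. Since $\min(1/y,2)\le1+2(1-y)$, induction gives
$$\mathbb E\,2^{\operatorname{dist}(F,\mathcal G)}\le\frac{1-\frac\rho2+\frac\rho2\min(1/y,2)}{\pi_0}\le\frac{1+\rho(1-y)}{\pi_0}\le\frac1\pi.\qquad∎$$

## 3. A round of oblivious binary search

Fix the constants
$$a=2^{55},\quad B=2^{70},\quad \sigma=B^{-20},\quad \beta=2^{-7},\quad \varepsilon=2^{-3a-72}.$$

### 3.1 Construction

Divide the padded wires into *rows* $((i-1)Q,iQ]$, for $i\in\mathbb Z$. Divide each row into *levels* $j=0,\dots,J$. Level $j$ consists of a *minus half* and a *plus half*, with $q_j$ wires each. Thus $Q=2\sum_jq_j$. We use two kinds of array:

- *flat*, where $q_j=q$ for all $j$;
- *tapered*, where $q_j=B^{J-j}$.

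Comparators between different rows will always put the larger value in the later row. Within a row we allow either orientation. To implement this, apply the ordinary comparator and then, if needed, exchange the *names* of its two wires. These renamings are fixed in advance and preserve rows. In terms of names, a faulty comparator within a row may exchange its inputs, while a faulty comparator between rows does nothing.

A *step of parity* $i\in\{0,1\}$ acts in parallel on the pairs of levels $(j,j+1)$ with $0\le j<J$ and $j\equiv i\pmod2$. Let the *scale* $w$ be a positive integer. All separators have parameter $\varepsilon$.

**Up step.** For the pair $(j,j+1)$, divide the rows into consecutive blocks of $\lambda=2^jw$ rows. For each block $I$, apply a separator in which

- $S$ is level $j$ of block $I$;
- $V^+$ consists of the plus halves of level $j+1$ in block $I+2$;
- $V^-$ consists of the minus halves of level $j+1$ in block $I-2$.

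These separators are disjoint and cover both levels. They have $\mu=\lambda q_{j+1}$ and $b\in\{2,2B\}$. **Each of their comparators joins rows more than $2^jw$ apart.**

**Down step.** For the pair $(j,j+1)$, work within each row.

- In a flat array, apply a separator whose $S$ is level $j+1$ and whose $V^\pm$ are the halves of level $j$.
- In a tapered array, divide the two levels into groups, each with one wire of level $j+1$ and $B$ wires of level $j$. Sort each group so that its median ends on level $j+1$.

A **round** consists of 30 up steps of alternating parity, followed by 20 down steps of alternating parity. It may end with a constant-depth *clean-up* that acts on level 0 only; this is specified in Section 5.1. The depth of a round is at most an absolute constant $H$.

### 3.2 Tokens and weights

Fix a row $\tau$, which the network does not know. A *token* is a one in a row before $\tau$, or a zero in a row after $\tau$. The content of row $\tau$ is arbitrary. We follow values through comparators as particles.

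Ones never move to earlier rows, and zeros never move to later rows. So, whatever the faults, no token is created, and no token moves away from row $\tau$. A token disappears when it reaches or crosses that row.

For a wire on level $j$, at a distance of $d\ge1$ rows from $\tau$, put
$$\ell=\log(d/w),\qquad h=\max(0,\ell-18),\qquad u=ah+|j-h|,\qquad \varphi=2^u .$$
Call $\varphi$ the *weight*. The level records the current step length of the search, and $u$ penalizes both distance and an unsuitable step length.

The *target zone* $Z$ is the set of wires with $j=h=0$. Thus $\varphi\geq1$ everywhere, $\varphi=1$ on $Z$, and $|Z|=2^{20}wq_0$. Let $\psi=\varphi$ outside $Z$ and $\psi=0$ on $Z$. For a function $f$ and a wire set $X$, write $f(X)=\sum_{p\in X}f(p)$.

For fixed $j$, the quantity $u$ is nondecreasing in $h$. A step changes a token's level by at most one. Hence:

**(W)** Whatever the faults, a step at most doubles a token's weight. A clean-up increases neither its $\varphi$ nor its $\psi$.

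A configuration with token set $X$ is *admissible* if all tokens have $d\le2^Jw$, and
$$|X|\le q\ \ \text{(flat array)},\qquad \varphi(X)\le\sigma wq_0\ \ \text{(tapered array)}.$$
No balance between the two sides of $\tau$ is assumed. In particular, erasing tokens by flipping their values preserves admissibility.

### 3.3 Contraction without faults

**Lemma 5.** If a fault-free round takes an admissible configuration with token set $X$ to one with token set $X'$, then $\psi(X')\le\beta\varphi(X)$.

*Proof.* By (W) we may ignore the clean-up. Call a separator of an up step *clear* if all its wires lie on one side of $\tau$ and have $d\ge\lambda$. A token *strays* if it ends an up step on the lower level of a clear separator, or ends a down step on the upper level of a pair.

**Tokens that stray.** We claim that, in each step, the straying tokens have total weight after the step at most $2^{-68}$ times the total token weight before it.

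Consider a clear separator for the pair $(j,j+1)$, containing $\kappa$ tokens. We first check that $\kappa\le\mu$. In a flat array this is immediate. In a tapered array, each of these tokens has $h\ge j-18$, so its weight is at least $B^{j-18}$. By (W),
$$\kappa\le2^{50}\sigma wq_0B^{18-j}\le wB^{J-j-1}\le\mu .$$
By Lemma 2, at most $\varepsilon\kappa$ of the tokens stray. Distances within the separator differ by a factor of at most 6, so weights differ by a factor of at most $2^{3a+4}$. Since $\varepsilon2^{3a+4}=2^{-68}$, the claim holds for up steps.

In a down step, consider one pair of levels in one row. Weights there differ by a factor of at most 2. In a flat array, at most an $\varepsilon$ fraction of the tokens stray. In a tapered array, the fraction is at most $2/B$, because the median of a group is a token only if most of the group consists of tokens. This proves the claim.

By (W), the tokens that ever stray have total final weight at most
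$$50\cdot2^{-68}\cdot2^{49}\varphi(X)\le2^{-13}\varphi(X).$$

**Tokens that survive and never stray.** It now suffices to show that each such token ends in $Z$ or has its $u$ decreased by at least 8, because $2^{-8}+2^{-13}\le\beta$.

Use unprimed symbols for its initial values and primed symbols for its final values. Let $j_1$ be its level after the up steps. Each down step, except possibly the first, lowers its level by one until it reaches level 0. Therefore
$$\max(0,j_1-20)\le j'\le\max(0,j_1-19).\tag{1}$$

*Case 1: $j\ge\ell-4$, and the token does not move during the up steps.* Then $h'=h$ and $j_1=j$. If $h=0$, then by (1) the token ends in $Z$ or $u'\le u-19$.

If $h>0$, then $j-h\ge14$, and (1) gives $j'-h\ge-6$. When $j'\ge h$, (1) gives $u'\le u-19$. When $j'<h$, we have $|j'-h|\le6$, so $u'\le u-8$.

Assume from now on that Case 1 does not hold. Then
$$j_1<\ell+1.\tag{2}$$
Indeed, if the token does not move during the up steps, then $j_1=j<\ell-4$. Otherwise, suppose its last such move is between levels $i$ and $i+1$. That move covers more than $2^iw$ rows, so $i<\ell$.

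*Case 2: $h-h'\ge2^{-48}$.* Then $u'\le u-(a-1)2^{-48}+50\le u-8$.

*Case 3: $h-h'<2^{-48}$ and $h'=0$.* Then $\ell<19$, so $j_1\le19$ by (2). By (1), the token ends in $Z$.

*Case 4: $h-h'<2^{-48}$ and $h'>0$.* Here $h-h'=\log(d/d')\ge1-d'/d$, so
$$d-d'<2^{-48}d.\tag{3}$$
If $j\ge\ell-4$, then the token moves during the up steps, since Case 1 fails. Its first move covers more than $2^{j-1}w\ge d/32$ rows, contradicting (3). So $j<\ell-4$. Also $\ell\le J$ by admissibility.

Suppose the token starts an up step on a level at most $\ell-4$. Any separator containing it has $\lambda\le d/16$, while the token's distance exceeds $d/2\ge8\lambda$. That separator is therefore clear, and the token ends the step on its upper level.

Hence, within the first two steps, the token rises from level $j$ to level $j+1$, covering more than $2^jw$ rows. By (3), $j<\ell-48=h-30$. Its level thus stays below $h$ throughout, and it rises in every up step except possibly the first. So $j_1\ge j+29$, and (1) gives $j+9\le j'<h$. Since $h'\le h$,
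$$u'\le ah+(h-j')\le u-9.\qquad∎$$

## 4. Handling faults for all inputs at once

An input may be chosen to place its tokens exactly where the faults are. We deal with this by using multipliers that depend on the faults but not on the input.

For an input wire $p$ of a round, let $N(p)$ be the set of output wires reachable from $p$ through the circuit. Then $|N(p)|\le\Delta:=2^H$. Call an output *dirty* if it is reachable from a faulty comparator of the round. Let $\chi(p)=1$ if $N(p)$ contains a dirty output, and $\chi(p)=0$ otherwise. Each output is reachable from fewer than $\Delta$ comparators, so $\Pr[\chi(p)=1]\le\Delta^2\rho$. Put $\Gamma=2^{50}/\beta$.

**Lemma 6.** Suppose a round, with any fault set, takes an admissible configuration with token set $X$ to one with token set $X'$. Let $g\ge0$ be any function on the wires, and let $\hat g(p)=\max_{p'\in N(p)}g(p')$. Then
$$(\psi g)(X')\le\beta\sum_{p\in X}\varphi(p)\,(1+\Gamma\chi(p))\,\hat g(p).$$

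*Proof.* Each token on a dirty output comes from a distinct $p\in X$ with $\chi(p)=1$. By (W), it contributes at most $2^{50}\varphi(p)\hat g(p)$.

All other tokens of $X'$ belong to the token set $X^\circ$ of the fault-free output. Fix $v\ge0$, and erase from the input all tokens $p$ with $\hat g(p)\le v$. An output $p'$ with $g(p')>v$ is not reachable from any erased token, so its fault-free value is unchanged. Lemma 5, applied to the modified input, gives
$$\psi\big(\{p'\in X^\circ:g(p')>v\}\big)\le\beta\,\varphi\big(\{p\in X:\hat g(p)>v\}\big).$$
Integrating over $v$ gives $(\psi g)(X^\circ)\le\beta(\varphi\hat g)(X)$. Add the two contributions. ∎

Now consider rounds numbered $0,\dots,T-1$. Let $N_s$ and $\chi_s$ refer to round $s$, and let $X_s$ be the token set after $s$ rounds. Define, backwards in time,
$$g_{T,T}=1,\qquad g_{s,T}(p)=(1+\Gamma\chi_s(p))\max\Big\{1,\ \tfrac12\max_{p'\in N_s(p)}g_{s+1,T}(p')\Big\}.$$
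The function $g_{s,T}$ is at least 1, is nondecreasing in the fault set, and depends only on the faults in rounds $s,\dots,T-1$. If the configuration before round $s$ is admissible, Lemma 6 gives
$$(\psi g_{s+1,T})(X_{s+1})\le2\beta\,(\varphi g_{s,T})(X_s),\tag{4}$$
where $\varphi$ and $\psi$ are taken at the scale of round $s$.

**Lemma 7.** For every $\xi\in(0,1]$ and all sufficiently small $\rho$, depending only on $\xi$, we have $\mathbb E\,g_{s,T}(p)\le1+\xi$ for all $s,T,p$.

*Proof.* Choose $\theta\ge1$ with $\Delta2^{-\theta}\le\xi/4$. Then take $\rho$ with $\Delta^2\rho(1+\Gamma)^\theta\le\xi/4$. Let $G_s=\sup_p\mathbb E[g_{s,T}(p)^\theta]$. Different rounds have independent faults, so bounding the maximum by a sum gives
$$G_s\le(1+\xi/4)(1+\xi G_{s+1}/4).$$
If $G_{s+1}\le2$, the right side is at most $1+\xi\le2$. As $G_T=1$, induction gives $G_s\le1+\xi$. Finally, $g_{s,T}\le g_{s,T}^\theta$. ∎

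## 5. Thinning and gathering

In this section the fault rate is at most a sufficiently small absolute constant $\rho_0\le1/8$. In particular, $\mathbb E\,g_{s,T}(p)\le2$.

For inputs of type $t$, let $\tau$ be the row containing wire $t$. The tokens are then exactly the misplaced values outside row $\tau$. If there are $\kappa_-$ tokens before $\tau$ and $\kappa_+$ after it, then
$$|X|\le e\le|X|+Q,\qquad e\le2\min(\kappa_-,\kappa_+)+2Q.\tag{5}$$

### 5.1 Reducing the number of misplaced items

**Proposition 8.** For all sufficiently large $m$, there is a network on $m$ wires, of depth $O(\log m)$, that takes arbitrary inputs to $e\le6m^{0.99}$ with probability $m^{-O(1)}$.

*Proof.* **Construction.** Use a tapered array with $J=\lfloor(\log m)/100\rfloor$. Then $q_0\le m^{0.7}$ and $2q_0\le Q\le4q_0$. Let $R$ be the least power of two with $RQ\ge m$, so that $m^{0.3}/4\le R\le m/q_0$. All tokens lie in the set $W$ of wires in rows $1,\dots,R$ other than $\tau$.

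Run $a+3$ rounds at each of the scales
$$w_0=16R/\sigma,\quad w_0/2,\quad w_0/4,\quad\dots,\quad R/2^J .$$
There are $T=O(\log m)$ rounds in all. Each scale $w$ is a power of two, is at least $m^{0.29}/4$, and satisfies $d\le2^Jw$ throughout $W$.

Put $\eta=2^{-a-4}\sigma$ and $\varepsilon'=2^{-25}\eta$. The clean-up at scale $w$ is as follows. Divide the rows into intervals of $2^{20}w$ rows. In each interval, list the $M=2^{21}wq_0$ wires of level 0 in row order, and apply Lemma 3 with parameter $\varepsilon'$. Then do the same with the intervals shifted by $2^{19}w$ rows.

One of these near-sorters, determined by $\tau$, contains all of $Z$. Let $f_s$ be its number of faults in round $s$.

**One round.** Write $g_s=g_{s,T}$. Suppose the configuration before round $s$ is admissible. At that round's scale $w$, put
$$P=(\varphi g_s)(X_s),\qquad P'=(\varphi g_{s+1})(X_{s+1}).$$
By (4), and since $\varphi=1$ on $Z$,
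$$P'\le2\beta P+|X_{s+1}|+(g_{s+1}-1)(Z).$$

To bound $|X_{s+1}|$, apply Lemma 6 with $g=1$ to the round without its clean-up. The indicator $\chi$ of this shorter round is at most $\chi_s$. So at most $\beta P$ tokens lie outside $Z$ when the clean-up starts, and this number does not grow during the clean-up.

By (F2), the output of the near-sorter containing $Z$ is within distance $\varepsilon'M+2f_s$ of a nondecreasing vector. Such a vector has no ones before row $\tau$ or no zeros after it. At that moment, therefore,
$$\min(\kappa_-,\kappa_+)\le\varepsilon'M+2f_s+\beta P .$$
By (5) and (F1), $|X_{s+1}|\le2(\varepsilon'M+2f_s+\beta P)+2Q$. Hence
$$P'\le4\beta P+\Xi_s,\qquad \Xi_s:=2\varepsilon'M+2Q+4f_s+(g_{s+1}-1)(Z).\tag{6}$$

**The good event.** The variable $\Xi_s$ depends on the input only through $\tau$. Each of its four terms has expectation at most $\eta wq_0/8$:

- the first, by the choice of $\varepsilon'$;
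- the second, because $Q\le4q_0$ and $w$ is large;
- the third, because $\mathbb Ef_s\le\rho_0HM$ and $\rho_0$ is small;
- the fourth, by Lemma 7, because $\rho_0$ is small.

By Markov's inequality, each event $\{\Xi_s\le\eta wq_0\}$ has probability at least $1/2$.

At scale $w_0$ we have $h=0$ on $W$, so $\varphi(W)\le R\sum_j2q_j2^j\le4Rq_0$. Hence the event $\{(\varphi g_0)(W)\le\sigma w_0q_0\}$ also has probability at least $1/2$.

These $T+1$ events are down-closed. By Harris's inequality, they all hold with probability at least $2^{-T-1}=m^{-O(1)}$. Assume that they do.

**Induction.** We show that $P\le\sigma wq_0$ before every round, which implies admissibility. This holds initially. By (6), $P'\le P/2+\eta wq_0$, so it persists within a scale.

After $a+3$ rounds at scale $w$, the potential is at most
$$(2^{-a-3}\sigma+2\eta)wq_0=2^{-a-2}\sigma wq_0 .$$
Halving $w$ raises $h$ by at most 1, and so multiplies $\varphi$ by at most $2^{a+1}$. The potential at the new scale is thus at most $\sigma(w/2)q_0$, as required.

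At the end, $|X_T|\le\sigma Rq_0/2^J\le2m^{0.99}$. By (5), $e\le6m^{0.99}$. ∎

### 5.2 Bringing a few misplaced items close to their destination

**Proposition 9.** For integers $m\ge2$, $K\ge1$ and $L\ge\log m$, there is a network on $m$ wires, of depth $O(L)$, that takes $e\le K$ to $\operatorname{rad}=O(K^{1.001}\log m)$ with probability $1-2^{-L}$.

*Proof.* We may assume $K\le m$. Use a flat array with $q=K$ and $J=\lceil\log m\rceil$. Run $T_1$ rounds at scale $w=1$, without clean-ups, where $T_1$ is chosen below. Every configuration that occurs is admissible.

All tokens lie in the set $W$ of wires in rows $1,\dots,m$ other than $\tau$. Put $\Phi=\varphi(W)$. Then $1\le\Phi\le mQ\,2^{(a+1)J}=m^{O(1)}$.

For $s<T\le T_1$, inequality (4) gives
$$(\varphi g_{s+1,T})(X_{s+1})\le\tfrac1{64}(\varphi g_{s,T})(X_s)+g_{s+1,T}(Z).$$
Iterating,
$$\varphi(X_T)\le64^{-T}(\varphi g_{0,T})(W)+\sum_{s=1}^{T}64^{-(T-s)}g_{s,T}(Z).\tag{7}$$

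Define the events
$$E(0,T)=\{(\varphi g_{0,T})(W)>32^T\},$$
$$E(s,T)=\{g_{s,T}(Z)>32^{T-s}|Z|\}\qquad(1\le s<T).$$
By Markov's inequality, their probabilities are at most $\Phi16^{-T}$ and $16^{-(T-s)}$ respectively. Call $T$ *calm* if no event $E(s,T)$ with $0\le s<T$ occurs. The existence of a calm $T\in[1,T_1]$ is a down-closed event.

If there is no calm time, we can work backwards from $T_1$ to find a chain $T_1=s_0>s_1>\dots>s_r=0$ such that every $E(s_{i+1},s_i)$ occurs. For a fixed chain, these events depend on disjoint sets of rounds, so they are independent. There are at most $2^{T_1}$ chains. The probability of having no calm time is therefore at most $\Phi8^{-T_1}$. This is at most $2^{-L}$ for some $T_1=O(L)$.

At a calm time, (7) gives $\varphi(X_T)\le1+2|Z|=O(K)$. Every token then has $2^{ah}=O(K)$, so $d=O(K^{1/a})$. As $Q=O(K\log m)$, the radius is $O(K^{1+1/a}\log m)$. By (F1), it does not grow afterwards. ∎

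### 5.3 Sorting at low confidence

**Proposition 10.** There is a network on $n$ wires, of depth $O(\log n)$, that takes arbitrary inputs to $e=O(1)$ with probability $n^{-O(1)}$ at rate $\rho_0$.

*Proof.* Suppose $\operatorname{rad}\le D$, and let $m=4D$. In windows, apply Proposition 8 followed by Proposition 9, with $K=\lceil6m^{0.99}\rceil$ and $L=\lceil\log m\rceil$. This has depth $O(\log D)$ and succeeds with probability $D^{-O(1)}$. The new radius is $O(D^{0.991}\log D)$. This is at most $\lfloor D^{0.995}\rfloor$ whenever $D$ exceeds an absolute constant $D_*$.

Start with $D=n$ and iterate until $D\le D_*$. The values of $\log D$ decrease geometrically, and the stages have independent faults. So the total depth is $O(\log n)$, and the success probability is $n^{-O(1)}$. At the end, $e\le2D_*$. ∎

## 6. Correcting at high confidence

Call a fault set $F$ *safe* if the network sorts all inputs after the deletion of any subset of $F$. Put $\rho_1=\rho_0/2\le1/16$.

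**Proposition 11.** For integers $n\ge2$ and $L\ge\log n$, there is a network on $n$ wires, of depth $O(L)$, whose fault set at rate $\rho_1$ is safe with probability at least $1-2^{-L}$.

*Proof.* We may assume that $L$ exceeds a large absolute constant. The network has five stages, each of depth $O(L)$. For each fixed type $t$, each stage will achieve its goal on a down-closed event of probability at least $1-2^{-L}$.

**Stage 1: to $e=O(L)$.** Use the network of Proposition 10. Its good family $\mathcal G$ for type $t$ has probability at least $n^{-C}$ at rate $\rho_0$, for an absolute constant $C$. By Lemma 4 and Markov's inequality, at rate $\rho_1$ we have
$$\operatorname{dist}(F,\mathcal G)\le L+C\log n$$
with probability at least $1-2^{-L}$. This event is down-closed. On it, (F2) shows that every type-$t$ input yields $e=O(L)$.

**Stage 2: to $\operatorname{rad}\le L^3$.** Apply Proposition 9 with $m=n$ and $K=O(L)$. The radius becomes $O(L^{1.001}\log n)$, which is at most $L^3$.

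**Stage 3: to $e=O(\log^2L)$.** Batcher's sorting network [2] on $4L^3$ wires has depth at most some integer $b=O(\log^2L)$, and size at most $L^4$. Replace each comparator by a *bundle* of $r=\lceil L/b\rceil$ consecutive copies, and apply the result in windows.

A bundle acts correctly unless all its copies are faulty. Since $L^4\le2^{r/2}$, the probability that $2b$ or more bundles fail in the relevant window is at most
$$(L^42^{-r})^{2b}\le2^{-rb}\le2^{-L}.$$
Otherwise, (F2) gives $e\le4b$.

**Stage 4: to $\operatorname{rad}\le D:=\lfloor L^{1/3}\rfloor$.** The radius is still at most $L^3$. Apply Proposition 9 in windows, with $m=4L^3$, $K=4b$ and the present $L$. The radius becomes $O(\log^4L)$, which is at most $D$.

**Stage 5: to sorted.** Perform $2L$ *sweeps*. Each sweep applies all $[i:i+1]$ with $i$ odd, and then all those with $i$ even. The incoming vector has at most $D^2$ inversions, so it changes in at most $D^2$ sweeps.

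Suppose some incoming vector remains unsorted. For each sweep, record whether the vector changes, and record the position of its leftmost pattern $10$ at the start of the sweep. The number of possible records is at most
$$2^{2L}(2D)^{D^2+1}\le2^{3L}.$$
In each sweep without a change, the comparator at the recorded position is faulty. So each record specifies at least $2L-D^2\ge L$ distinct comparators that must be faulty. The event that no record has all its specified comparators faulty is down-closed. Its probability is at least $1-2^{3L}16^{-L}=1-2^{-L}$.

A union bound over stages and types shows that $F$ is safe except with probability at most $5n2^{-L}$. Replacing $L$ by $2L+3$ completes the proof. ∎

## 7. Proof of Theorem 1

### Upper bound

Call $F$ *$L$-safe* if $F\cup A$ is safe for every set $A$ of at most $L$ comparators. This property is down-closed. Let $\rho_*=\rho_1/2$. We first show:

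**(∗)** For every integer $L\ge\log n$, some network of depth $O(L)$ has an $L$-safe fault set with probability at least $1-2^{-L}$ at rate $\rho_*$.

Apply Proposition 11 with $L'=\lceil L+L\log(1/\rho_*)\rceil$. Let $F$ and $F'$ be independent fault sets at rate $\rho_*$. Their union has rate at most $\rho_1$. If $F$ is not $L$-safe, fix a set $A$ witnessing this. With conditional probability at least $\rho_*^L$ we have $A\subseteq F'$, and then $F\cup F'$ is not safe. So
$$\Pr[F\text{ is not }L\text{-safe}]\le\rho_*^{-L}2^{-L'}\le2^{-L},$$
which proves (∗).

*Suppose $\rho\ge\rho_*$.* Use (∗) with $L=k+\lceil\log(n/\delta)\rceil$. Replace each comparator by a bundle of
$$r=\left\lceil\frac{\log(1/\rho_*)}{\log(1/\rho)}\right\rceil=O\!\left(\frac1{\log(1/\rho)}\right)$$
copies. Bundles fail independently, each with probability at most $\rho_*$. A further $k$ deletions destroy at most $k$ more bundles. So the network is $(\rho,\delta,k)$-tolerant. Since $\log(1/\rho)\ge1-\rho$, its depth is $O(rL)=O(\Lambda)$.

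*Suppose $\rho<\rho_*$.* Let $\gamma=\lfloor\log(1/\rho)/\log(1/\rho_*)\rfloor\ge1$, so that $\rho\le\rho_*^\gamma$. Use (∗) with
$$L=k+\big\lceil\log n+\gamma^{-1}\log(1/\delta)\big\rceil=O(\Lambda).$$
A fault set at rate $\rho_*^\gamma$ is the intersection of $\gamma$ independent fault sets at rate $\rho_*$. It is $L$-safe if any one of them is. So the failure probability at rate $\rho$ is at most $2^{-\gamma L}\le\delta$.

In both cases the depth is $O(\Lambda)$, and hence the size is $O(n\Lambda)$.

### Lower bound

We use the standard argument about adjacent comparators. Consider a $(\rho,\delta,k)$-tolerant network. Some subnetwork of it sorts, so its size is at least $\log n!=\Omega(n\log n)$.

Let $c_i$ be the number of copies of $[i:i+1]$. No other comparator changes the input $0^{i-1}\,1\,0\,1^{n-i-1}$. So, with probability at least $1-\delta$, at least $k+1$ copies of every $[i:i+1]$ survive the random deletion. This has two consequences.

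First, Markov's inequality gives $c_i(1-\rho)\ge(k+1)/2$ for every $i$. The size is therefore $\Omega(nk/(1-\rho))$.

Second, $\prod_i(1-\rho^{c_i})\ge1-\delta$, so $\sum_i\rho^{c_i}\le-\ln(1-\delta)\le3\delta/2$. By convexity, the mean $\bar c$ of the $c_i$ satisfies $\rho^{\bar c}\le3\delta/n$. Since $n/\delta\ge4$, we have $3\delta/n\le(\delta/n)^{1/5}$, and so
$$\bar c\ge\frac{\log(n/\delta)}{5\log(1/\rho)} .$$

Together, the three bounds show that the size is $\Omega(n\Lambda)$. A layer has at most $n/2$ comparators, so the depth is $\Omega(\Lambda)$. ∎

## References

1. M. Ajtai, J. Komlós and E. Szemerédi. Sorting in $c\log n$ parallel steps. *Combinatorica* 3 (1983), 1–19.
2. K. E. Batcher. Sorting networks and their applications. *AFIPS Spring Joint Computer Conference* (1968), 307–314.
3. U. Feige, P. Raghavan, D. Peleg and E. Upfal. Computing with noisy information. *SIAM J. Comput.* 23 (1994).
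4. T. E. Harris. A lower bound for the critical probability in a certain percolation process. *Proc. Cambridge Philos. Soc.* 56 (1960).
5. D. E. Knuth. *The Art of Computer Programming*, Vol. 3, Section 5.3.4.
6. T. Leighton, Y. Ma and C. G. Plaxton. Breaking the $\Theta(n\log^2n)$ barrier for sorting with faults. *J. Comput. System Sci.* 54 (1997), 265–304.
7. Y. Ma. An $O(n\log n)$-size fault-tolerant sorting network. *STOC* 1996.
8. M. S. Paterson. Improved sorting networks with $O(\log N)$ depth. *Algorithmica* 5 (1990).
9. M. Piotrów. Depth optimal sorting networks resistant to $k$ passive faults. *SODA* 1996; *SIAM J. Comput.* 33 (2004).
10. G. Stachowiak. Fibonacci correction networks. *SWAT* 2000.
11. M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81 (1995).
12. B. Teo and J. Scarlett. Noisy adaptive group testing via noisy binary search. arXiv:2106.12193 (2021).
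13. A. C. Yao and F. F. Yao. On fault-tolerant networks for sorting. *SIAM J. Comput.* 14 (1985), 120–128.
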